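\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\ii}{\mathbf i}
\newcommand{\ee}{\mathsf e}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Band}{\mathrm{Band}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Robust Reconstruction for Holonomic Signals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $k$-Fourier-sparse signal solves a linear differential equation of order $k$ with constant coefficients. It can be reconstructed from noisy samples in time polylogarithmic in its frequency $F$. We show that, on almost all of the time window, the same holds when the unknown equation has \emph{polynomial} coefficients. This class contains chirps of every degree, damped oscillations, and sparse expansions in the classical special functions.
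\begin{itemize}
\item \textbf{Holonomic interpolation.} Any solution of an unknown equation of order $k$ and degree $D$ can be reconstructed under arbitrary $L^2$ noise in time $\poly(k,D,1/\epsilon,\log(F/\delta))$. Outside a set of measure $\epsilon$, the error is at most $1+\epsilon$ times the noise plus $\delta$ times the signal. We assume no separation, conditioning or signal-to-noise ratio.
\item \textbf{Every fixed dimension.} The same holds for integrable systems in $d=O(1)$ variables, and for sums of $k$ waves with arbitrary polynomial phases.
\end{itemize}
Neither the exceptional set nor the ratio $1$ can be avoided. The main algorithmic tool is a version of Sudan's list decoder over the reals that tolerates error in every value.
\end{abstract}

\section{Introduction}

Sparse Fourier algorithms reconstruct a signal in time governed by the size of its description, rather than by how fast it oscillates. In \emph{Fourier interpolation} we may sample $x(t)=x^*(t)+g(t)$ for $t\in[0,1]$, where $g$ is arbitrary noise and
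\[
x^*(t)=\sum_{j=1}^k v_je^{2\pi\ii f_jt},\qquad |f_j|\le F .
\]
The goal is a signal $y$ with $\|y-x^*\|\le C\|g\|+\delta\|x^*\|$, in time polylogarithmic in $F$.

Chen, Kane, Price and Song \cite{ckps} gave the first such algorithm that needs no frequency gap. Gao, Song, Sun, Weinstein and Zhang \cite{gsswz} organized the problem into Frequency Estimation followed by Signal Estimation. They lowered $C$ to $3+\sqrt2+\epsilon$, and to $\sqrt2+\epsilon$ if a small part of the window is given up, a relaxation also used in \cite{llm}. The sample complexity then fell to $\widetilde O(k^4)$ \cite{sswz} and $\widetilde O(k^3)$ \cite{zhang}. For constant accuracy, Cai, Chen, Shao and Wang \cite{ccsw} recently reached $\widetilde O(k)$ samples and time.

All of these algorithms need frequencies that are constant in time. Radar chirps, waves in an inhomogeneous medium, and Bessel, Airy or Hermite functions do not have this property. Already $e^{2\pi\ii Ft^2}$ has a spectrum of width $\Theta(F)$.

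Much less is known for such signals. Generalized Prony methods \cite{pp,sp} recover sparse eigenfunction expansions of a \emph{known} operator from \emph{exact} data. Gilbert, Gu, R\'e, Rudra and Wootters \cite{ggrrw} gave a robust sublinear-time algorithm for discrete Jacobi transforms. It needs a known family and a separated support, and it does not cover Hermite or Laguerre polynomials. For linear chirps, \cite{chirp} gives guarantees that depend on a separation between the instantaneous frequencies. Recovering an exact equation from numerical data is studied in \cite{ime}.

These examples have a common description. Each is \emph{holonomic}, meaning that it solves an equation
\begin{equation}\label{eq:ode}
p_k(t)\,x^{(k)}(t)+\dots+p_1(t)\,x'(t)+p_0(t)\,x(t)=0
\end{equation}
with polynomial coefficients. Fourier-sparse signals arise when the $p_j$ are constants. We therefore ask:
\begin{center}
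\emph{Can every solution of an unknown equation \eqref{eq:ode} be reconstructed from noisy samples,\\ in time polynomial in the size of the equation?}
\end{center}

\subsection{Our Results}

\paragraph{Holonomic interpolation}
The answer is yes, outside a set of small measure.

\begin{theorem}[Holonomic interpolation, informal version of Theorem~\ref{thm:holo}(b)]\label{thm:intro1}
Let $x^*$ solve \eqref{eq:ode} on $[0,1]$, where the $p_j$ are unknown polynomials of degree at most $D$ with $\|p_j\|_\infty\le F\|p_k\|_\infty$. There is an algorithm that samples $x=x^*+g$, runs in time $\poly(k,D,1/\epsilon,\log(F/\delta))$, and outputs a signal $y$. With probability $1-\epsilon$, there is a set $\mathcal E$ of measure at most $\epsilon$ such that
\[
\|y-x^*\|_{L^2([0,1]\setminus\mathcal E)}\le(1+\epsilon)\|g\|_{L^2}+\delta\|x^*\|_{L^2}.
\]
\end{theorem}

The equation may have singular points and turning points. Its instantaneous frequencies may cross or stay arbitrarily close. To our knowledge, no earlier algorithm for this class tolerates adversarial noise in time polylogarithmic in $F$.

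\begin{remark}
The result covers sums of $k$ terms that each solve their own equation (Remark~\ref{rem:sums}). Examples are $k$-term expansions in Jacobi, Hermite or Laguerre polynomials of degree up to $N$, which take time $\poly(k,\log N)$ at fixed accuracy. The degrees need not be separated, and the families may be unknown and mixed. Our sampling is continuous, whereas that of \cite{ggrrw} is discrete.
\end{remark}

\paragraph{Modulated signals in every fixed dimension}
The core of the paper is an algorithm for sums of waves with nonlinear phases.

\begin{theorem}[Fixed dimension, informal version of Theorems~\ref{thm:mod} and~\ref{thm:holo}(a)]\label{thm:intro2}
Fix $d$. The guarantee of Theorem~\ref{thm:intro1} holds on $[0,1]^d$ for
\begin{itemize}
\item sums $\sum_{j=1}^k a_j(t)e^{\theta_j(t)}$, where $a_j,\theta_j$ are complex polynomials of degree at most $D$;
\item coordinates of solutions of integrable rank-$k$ systems with rational coefficients.
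\end{itemize}
Here $\delta$ multiplies the total size of the terms, or the norm of the vector solution.
\end{theorem}

\paragraph{Limits}
No ratio below $1$ is possible, because the observation $x=0$ is consistent with both $x^*=1$ and $x^*=-1$. The exceptional set is also necessary. The narrow bump $e^{-F(t-t_0)^2}$ solves a first-order equation, and finding it takes $\Omega(\sqrt F)$ samples. The set remains necessary for purely oscillatory terms.

\begin{theorem}[Whole-window lower bound, informal version of Theorem~\ref{thm:lower}]
For sums of $k$ real polynomial phases of degree $2k$, reconstruction on the whole window requires $k^{\Omega(\log k)}$ samples.
\end{theorem}

\begin{remark}
If $|x^*|\le1$, clipping $y$ to the unit disc gives a whole-window guarantee with extra error $2\sqrt\epsilon$. Our exponents are large and grow with $d$, and we do not optimize them. For constant frequencies, the specialized algorithms above are much faster and need no exceptional set.
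\end{remark}

\section{Technical Overview}

We keep the split of \cite{gsswz} into locating the oscillations and fitting their amplitudes. Hashing into frequency bins is no longer available: a chirp sweeps through all the bins, so no short filter isolates it.

\paragraph{Step 1: Noisy list recovery}
Local measurements give, at each of many times $t$, a short unlabeled list of approximate frequencies. We must join them into curves. As in Sudan's decoder \cite{sudan,alrs}, we find a polynomial $Q(t,\omega)$ that vanishes on all the data. Counting zeros then fails, because the data are only near the true curve. (See \cite{ak} for earlier work on noisy curve fitting.) Instead we express ``$Q$ has a root near the true curve at time $t$'' by one polynomial inequality of low degree. A VC-dimension bound extends this inequality from the sampled times to most times.

\paragraph{Step 2: Phase estimation}
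Approximate phases let us demodulate the signal on a window twice as long, which doubles the frequency resolution. Repeating Step~1 over $\log F$ scales finds, on most short cells, each polynomial phase that correlates with the signal. This is an analogue of the Goldreich--Levin algorithm \cite{gl}.

\paragraph{Step 3: Signal estimation}
We project the signal onto frequency bands around the known phases, and run Step~2 on the residual. The band radius is random. So each true component is, up to exponentially small error, either inside the bands or orthogonal to them. A round then either captures a new component or already has error $(1+\epsilon)\|g\|$.

\paragraph{Step 4: From equations to phases}
We show that on most cells of inverse-polynomial size, every solution is a sum of $k$ exponentials with holomorphic phases. Such phase functions underlie frequency-independent solvers for \emph{known} equations \cite{hbr,hb}. We need them with polynomial dependence on $k$ and with no eigenvalue separation. As in the formal theory of connections \cite{kedlaya}, we work with endomorphisms of the solution space. One singular value decomposition gives rank-one projections that are bounded at two complex points. An exponential dichotomy estimate, in the spirit of \cite{coppel}, bounds them on a polydisc in between.

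\section*{Paper Organization}
Section~\ref{sec:def} defines the problem, and Section~\ref{sec:prelim} collects tools. Sections~\ref{sec:list}--\ref{sec:holo} carry out Steps 1--4. Appendix~\ref{sec:lower} proves the lower bound.

\paragraph{Notations.}
The dimension $d$ is fixed. The constants $c,C$ and the exponents in $\poly$ depend only on $d$. Let $U=[0,1]^d$ and $\ee(\phi)=e^{2\pi\ii\phi}$. For vectors, $|\cdot|$ and $\dist$ use the maximum norm. A \emph{phase} is a real polynomial of degree at most $D$.

An \emph{$h$-cell} is a cube of the grid of side $h$, and grid sides are always powers of two. For an $h$-cell $J$ with center $c_J$, we write
\[
\langle f_1,f_2\rangle_J=\frac1{\vol J}\int_Jf_1\overline{f_2},\qquad \|f\|_J^2=\langle f,f\rangle_J,\qquad J^*=\{z\in\CC^d:|z-c_J|\le4h\}.
\]
We assume $k,D\ge1$, $F\ge2$ and $\epsilon,\delta\in(0,0.1)$.

\section{Definitions of Holonomic Interpolation}\label{sec:def}

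The algorithm adaptively evaluates $x=x^*+g$ at points of $U$, where $g$ is any fixed square-integrable function. We count operations on real numbers, including floor, elementary functions and uniform sampling. The output $y$ is a sum of polynomially many terms $v\,\ee(\psi)$, with $\psi$ a real polynomial, on each cell of a grid of polynomial size.

\begin{definition}[Interpolant]
We call $y$ an \emph{$(\epsilon,\zeta)$-interpolant} if, for some $\mathcal E\subseteq U$ with $\vol\,\mathcal E\le\epsilon$,
\[
\|y-x^*\|_{L^2(U\setminus\mathcal E)}\le(1+\epsilon)\|g\|_{U}+\zeta .
\]
\end{definition}

\begin{definition}[Modulated signal]
A \emph{$(k,D,F)$-modulated signal} is a sum $x^*=\sum_{j=1}^ka_je^{\theta_j}$, where $a_j,\theta_j$ are complex polynomials of degree at most $D$ and $|\nabla\Im\theta_j|\le F$ on $U$. Its \emph{weight} is $\mathcal A=\sum_j\sup_U|a_j|\cdot\sup_U|e^{\theta_j}|$.
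\end{definition}

\begin{definition}[Holonomic system]
A \emph{$(k,D,F)$-system} is a system
\begin{equation}\label{eq:sys}
q\,\partial_iY=A_iY\qquad(i=1,\dots,d).
\end{equation}
Here $q$ and the entries of the $k\times k$ matrices $A_i$ are complex polynomials of degree at most $D$. We require that $\sup_U|q|=1$ and that the entries are at most $F$ in modulus on $U$. We also require \emph{integrability}: on every polydisc where $q\ne0$ there is a holomorphic invertible matrix solution $\Phi$. This is automatic for $d=1$. A \emph{solution} is a function $Y:U\to\CC^k$ that satisfies \eqref{eq:sys} wherever $q\neq0$.
\end{definition}

\section{Preliminaries}\label{sec:prelim}

\subsection{Tools and inequalities}

\begin{fact}[Markov brothers' inequality]\label{fac:markov}
If $\deg p\le D$ and $I$ is a cube of side $H$, then $\sup_I|\partial_ip|\le(2D^2/H)\sup_I|p|$. Hence $\sup_I|p|$ is at most twice the maximum of $|p|$ over the grid of spacing $H/(4dD^2)$ in $I$.
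\end{fact}

\begin{fact}[$\epsilon$-nets, \cite{behw}]\label{fac:net}
Fix a measurable $G\subseteq U$. The sets $G\cap\{R<0\}$, for real polynomials $R$ of degree at most $m$, have VC dimension at most $v=\binom{m+d}{d}$. With probability $1-\gamma$, a sample of at least $Cv\gamma^{-1}\log(2/\gamma)$ uniform points meets every such set of measure greater than $\gamma$.
\end{fact}

\begin{fact}[Bloch's theorem]\label{fac:bloch}
If $f$ is holomorphic on the disc $|z|<r$, its image contains a disc of radius $cr|f'(0)|$.
\end{fact}

The next lemma is the standard analysis of sampled regression, as in \cite{cp,gsswz}. We write $\Pi_V$ for the orthogonal projection onto $V$.

\begin{lemma}[Least squares]\label{lem:ls}
Let $V\subset L^2(U)$ be spanned by $N$ unimodular functions whose Gram matrix has all eigenvalues at least $1/2$. With probability $1-\gamma$, the least-squares fit $v\in V$ to $f$ on $CN^2/(\epsilon^2\gamma)$ uniform points satisfies $\|v-\Pi_Vf\|\le\epsilon\|f-\Pi_Vf\|$.
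\end{lemma}
\begin{proof}
An orthonormal basis $(u_i)$ of $V$ has $\sum_i|u_i(t)|^2\le2N$. With $m$ samples, its empirical Gram matrix $\widehat G$ satisfies $\mathbb E\|\widehat G-I\|_F^2\le4N^2/m$. Let $b$ be the vector of empirical inner products of $f-\Pi_Vf$ with the $u_i$. It has mean zero, so $\mathbb E\|b\|_2^2\le2N\|f-\Pi_Vf\|^2/m$. The coefficient vector of $v-\Pi_Vf$ is $\widehat G^{-1}b$. Now apply Markov's inequality to both bounds.
\end{proof}

\subsection{Polynomials are flat on most cells}

\begin{lemma}[Flatness at a random point]\label{lem:flat}
Let $p\neq0$ be a complex polynomial of degree at most $m$ in $n\le3d$ variables, and let $\eta,\gamma\in(0,1)$. For all $t\in[0,1]^n$ outside a set of measure $\gamma$, we have $p(t)\ne0$ and
\[
|p(z)-p(t)|\le\eta|p(t)|\qquad\text{for all }z\in\CC^n\text{ with }|z-t|\le c\eta\gamma/(m+1)^{n+2}.
\]
\end{lemma}
\begin{proof}
A nonzero univariate $u$ of degree at most $m$ has $|u'/u|\le m/\dist(\cdot,\text{zeros of }u)$. So $|u'|\le M|u|$ outside a real set of measure $2m^2/M$. Apply this along axis-parallel lines to every nonzero derivative $\partial^\alpha p$, with $M=2n(m+1)^{n+2}/\gamma$. Outside a set of measure $\gamma$ we get $|\partial^\alpha p(t)|\le M^{|\alpha|}|p(t)|$ for all $\alpha$. Taylor's formula gives $|p(z)-p(t)|\le(e^{nM|z-t|}-1)|p(t)|$.
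\end{proof}

We call a polynomial, or a vector of polynomials, \emph{$\eta$-flat on $J$} if $|p(z)-p(z')|\le\eta|p(z')|$ for all $z,z'\in J^*$. A nonzero flat polynomial has no zero in $J^*$. A \emph{family of phases} is $\eta$-flat on $J$ if $\nabla(\psi-\psi')$ is $\eta$-flat on $J$ for every two members $\psi,\psi'$.

\begin{corollary}[Flatness on most cells]\label{cor:flat}
Take any $n$ polynomials of degree at most $m$ and an $H$-cell $I$. If $h\le H/\poly(n,m,1/\eta,1/\gamma)$, then all of them are $\eta$-flat on all but a $\gamma$ fraction of the $h$-cells in $I$.
\end{corollary}
\begin{proof}
Rescale $I$ to $U$ and apply Lemma~\ref{lem:flat} with $\eta/4$ and $\gamma/n$. Every cell that contains a non-exceptional point has the property.
\end{proof}

These bounds do not depend on the size of the coefficients.

\subsection{Non-stationary phase}

Given $B\ge1$ and $\gamma\in(0,1/2)$, let $w_0$ be the convolution of $\mathbf 1_{[\gamma/2,1-\gamma/2]}$ with $B+1$ centered uniform densities of width $\gamma/(B+1)$. The \emph{window} is $w(t)=\prod_iw_0(t_i)$. It is of class $C^B$, takes values in $[0,1]$, vanishes outside $U$, and equals $1$ on $[\gamma,1-\gamma]^d$. Moreover, $|\partial_i^jw|\le M_w^j$ for $j\le B$, where $M_w=2(B+1)/\gamma$.

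\begin{lemma}[Non-stationary phase]\label{lem:nsp}
Let $\psi$ be a phase, $t_0\in U$ and $\Omega=|\nabla\psi(t_0)|>0$. Suppose $|\nabla\psi(z)-\nabla\psi(t_0)|\le\Omega/2$ on $U^*$. If $a$ is holomorphic with $|a|\le1$ on $U^*$, then
\[
\Big|\int_U\ee(\psi)\Big|\le\frac1\Omega,\qquad
\Big|\int_Uw\,a\,\ee(\psi)\Big|\le\Big(\frac{M_w+B}{\Omega}\Big)^B .
\]
\end{lemma}
\begin{proof}
Choose $i$ with $|\partial_i\psi(t_0)|=\Omega$. Then $b=1/(2\pi\ii\,\partial_i\psi)$ is holomorphic on $U^*$ with $|b|\le1/(\pi\Omega)$, and $\ee(\psi)=b\,\partial_i\ee(\psi)$. One integration by parts and Cauchy's estimate give the first bound.

For the second, integrate by parts $B$ times. There are no boundary terms. After $n$ steps the amplitude is $\sum_{j\le n}a_j\,\partial_i^jw$ with $a_j$ holomorphic. By induction and Cauchy's estimate, $\sum_jM_w^j\sup|a_j|\le((M_w+B)/\Omega)^n$, where the supremum is over the polydisc of radius $2-n/B$ about $c_U$.
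\end{proof}

\section{Noisy List Recovery}\label{sec:list}

In this section we turn unlabeled approximate frequencies at random points into short lists of phases. Suppose each $H$-cell $I$ has a list $\Theta_I$ of phases. We say that $\phi$ is \emph{$W$-covered at $t$} if the cell $I\ni t$ has some $\theta\in\Theta_I$ with $\sup_I|\nabla\phi-\nabla\theta|\le W$.

\begin{lemma}[Noisy list recovery]\label{lem:list}
Given $K,D,\gamma$, there are $n,L,\Lambda_0,1/H\le\poly(K,D,1/\gamma)$ and an algorithm as follows. Its input is $r,F'>0$, independent uniform points $t_1,\dots,t_n\in U$, and sets $\mathcal M_1,\dots,\mathcal M_n\subset\R^d$ of size at most $K$. It outputs lists $\Theta_I$ of size at most $L$ in time $\poly(K,D,1/\gamma,\log(2+F'/r))$.

Fix a measurable $G\subseteq U$ and a phase $\phi$ with $|\nabla\phi|\le F'$ on $U$. With probability $1-\gamma$ over the points, the following holds for every choice of the sets. If $\dist(\nabla\phi(t_l),\mathcal M_l)\le r$ whenever $t_l\in G$, then $\phi$ is $\Lambda_0r$-covered on $G$ outside a set of measure $\gamma$.
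\end{lemma}
\begin{proof}
Let $\gamma'=\gamma/(2d)$ and $\ell=\lceil C'K\gamma^{-1}\log(2/\gamma)\rceil$, and let $m=\ell D$. Let $n=O(m^d\gamma^{-1}\log(2/\gamma))$ be the sample size in Fact~\ref{fac:net} for degree $4m$ and parameter $\gamma'$.

\paragraph{Interpolation.}
Fix a coordinate $i$ and put $p=\partial_i\phi$. The real polynomials $Q(t,\omega)$ of degree at most $m$ in $t$ and at most $\ell$ in $\omega\in\R$ form a space of dimension greater than $\ell m^d/d!$. For large $C'$ this exceeds $nK$. So linear algebra gives $Q\ne0$ with $Q(t_l,\xi_i)=0$ for all $l$ and all $\xi\in\mathcal M_l$.

Let $q(t)$ be the leading coefficient of $Q$ in $\omega$. Where $q(t)\ne0$, let $\rho_1(t)\le\rho_2(t)\le\cdots$ be the real parts of the roots of $Q(t,\cdot)$. These functions are continuous.

\paragraph{Generalization.}
Write $Q(t,p(t)+z)=\sum_jQ_j(t)z^j$, and define
\[
R(t)=\sum_{j\ge1}(2r)^{2j}Q_j(t)^2-Q_0(t)^2,\qquad\deg R\le4m .
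\]
If $Q(t,\cdot)$ vanishes within distance $r$ of $p(t)$, then $|Q_0|\le\sum_{j\ge1}r^j|Q_j|$, and Cauchy--Schwarz gives $R(t)\ge0$. Conversely, suppose $Q(t,\cdot)$ has no complex zero within distance $4\ell r$ of $p(t)$. Factoring it gives $Q_0\ne0$ and $|Q_j|\le(4r)^{-j}|Q_0|$, so $R(t)<0$.

By the first implication, $G\cap\{R<0\}$ contains no sample point. By Fact~\ref{fac:net}, its measure is at most $\gamma'$. By the second implication, every other $t\in G$ with $q(t)\neq0$ has an index $a$ with $|\rho_a(t)-p(t)|\le4\ell r$.

\paragraph{One index per cell.}
Let $Z(t,s)$ be the resultant in $\omega$ of $Q(t,\omega)$ and $Q(t,2s-\omega)$. When $q(t)\ne0$, it vanishes exactly when $2s$ is a sum of two roots. In particular it vanishes at every $s=\rho_a(t)$, because $Q$ is real. For all but finitely many $r'\in(4\ell r,5\ell r)$, the polynomial
\[
q(t)\,Z(t,p(t)+r')\,Z(t,p(t)-r')
\]
is nonzero. Fix such an $r'$. The degree is $\poly(\ell,D)$, so by Corollary~\ref{cor:flat} we can choose $H$ so that this polynomial has no zero on all but a $\gamma'$ fraction of the $H$-cells. On such a cell no $\rho_a$ meets $p\pm r'$. Hence if $|\rho_a-p|\le4\ell r$ at one point of the cell, then $|\rho_a-p|\le5\ell r$ on the whole cell.

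\paragraph{The lists.}
The algorithm finds $Q$ for each coordinate. At the $n_0=\poly(D)$ nodes of Fact~\ref{fac:markov} in each cell, it computes every $\rho_a$, clipped to $[-F',F']$, to within $r$. This uses bisection and the Routh--Hurwitz count of roots in a half-plane \cite{bpr}. Nodes with $q=0$ receive the value $0$.

Each of the at most $L=\ell^d$ choices of one index per coordinate gives a vector at every node. The algorithm adds to $\Theta_I$ a phase $\theta$ whose gradient is the least-squares fit to these vectors.

Outside a subset of $G$ of measure $2d\gamma'=\gamma$, some choice is within $6\ell r$ of $\nabla\phi$ at all nodes of the cell. The node values of $\nabla\theta-\nabla\phi$ are an orthogonal projection of this error. So Fact~\ref{fac:markov} gives $\sup_I|\nabla\theta-\nabla\phi|\le\Lambda_0r$ with $\Lambda_0=12\ell\sqrt{dn_0}$.
\end{proof}

\section{Phase Estimation}\label{sec:phase}

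The goal of this section is to find every phase that correlates locally with an arbitrary function.

\begin{theorem}[Phase estimation]\label{thm:phase}
Given $D$, $F_0\ge2$ and $\tau,\gamma\in(0,1)$, there are $L,\Lambda,1/H,1/\sigma_0\le\poly(D,1/\tau,1/\gamma,\log F_0)$ with the following property. For any $\sigma\le\sigma_0$, Procedure \textsc{PhaseEst} samples $f\in L^2(U)$, runs in time $\poly(D,1/\tau,1/\gamma,\log F_0)$, and outputs a list of at most $L$ phases for each $H$-cell.

Fix a phase $\phi$ with $|\nabla\phi|\le F_0/\sigma$ on $U$. Call a $\sigma$-cell $J$ \emph{missed} if $|\langle f,\ee(\phi)\rangle_J|>\tau\|f\|_J$ and $\phi$ is not $(\Lambda/\sigma)$-covered on $J$. The expected fraction of missed cells is at most $\gamma$.
\end{theorem}

It will matter that $L$, $\Lambda$ and $H$ do not depend on $\sigma$. We set
\[
\tau_1=\frac{\tau^2}{6},\quad K=\Big\lceil\frac{32}{\tau_1^2}\Big\rceil,\quad\kappa=\frac{\tau_1}{30d},\quad S=\lceil\log_2F_0\rceil,\quad\gamma_1=\frac{\gamma\tau^2}{32(S+1)} .
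\]
We take $n,L,\Lambda_0,H$ from Lemma~\ref{lem:list} for $(K,D,\gamma_1)$, and put $\Lambda=(K+1)\Lambda_0$.

\paragraph{Procedure \textsc{PhaseEst}.}
Start with every list equal to $\{0\}$. For $h=2^{-S}\sigma,\,2^{-S+1}\sigma,\dots,\sigma$, draw $n$ fresh uniform points. For each point $t$, with $h$-cell $J'$ and $H$-cell $I$, do the following.
\begin{enumerate}
\item Form the \emph{candidates} $\psi=\theta+\langle\xi,\cdot\rangle$, for $\theta\in\Theta_I$ and $\xi\in(\kappa/h)\Z^d$ with $|\xi|\le3\Lambda/h$.
\item Estimate every $\langle f,\ee(\psi)\rangle_{J'}$ by an average over uniform points of $J'$.
\item Scan the candidates in decreasing order of estimated modulus. Select $\psi$ if $\nabla\psi(t)$ is at distance at least $K/h$ from all gradients selected so far. Stop after $K$ selections. The selected gradients form the set $\mathcal M$ of the point $t$.
\end{enumerate}
Then replace the lists by the output of Lemma~\ref{lem:list}, with $r=(K+1)/h$ and $F'=F_0/\sigma$.

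By Chebyshev's inequality and a union bound, polynomially many samples make all estimates at one scale accurate to $\tau_1\|f\|_{J'}/4$, with probability $1-\gamma_1$. The procedure does not need to know $\|f\|_{J'}$.

Call $t$ \emph{visible} if $|\langle f,\ee(\phi)\rangle_{J'}|>\tau_1\|f\|_{J'}$ for every dyadic cell $J'\ni t$ of side at most $\sigma$.

\begin{lemma}[Visible points]\label{lem:visible}
If a $\sigma$-cell $J$ has $|\langle f,\ee(\phi)\rangle_J|>\tau\|f\|_J$, then at least a $\tau^2/8$ fraction of $J$ is visible.
\end{lemma}
\begin{proof}
Normalize so that $\vol J=1$, $\|f\|_J=1$, and $u=\Re(f\,\ee(-\phi))$ has mean greater than $\tau$. Let $A$ be the union of the maximal dyadic subcells on which $u$ has mean at most $\tau/2$. By Cauchy--Schwarz, $\tau<\tau/2+\vol(J\setminus A)^{1/2}$. So $\vol(J\setminus A)>\tau^2/4$.

The dyadic subcells with $\|f\|^2_{J'}>8/\tau^2$ cover measure at most $\tau^2/8$. Every point outside them and outside $A$ is visible, since $(\tau/2)/(\sqrt8/\tau)>\tau_1$.
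\end{proof}

\begin{lemma}[One refinement]\label{lem:refine}
Suppose $h\le\kappa H/(4dD^2\Lambda)$ and the estimates are accurate. Suppose also that $t$ is visible, $\phi$ is $(2\Lambda/h)$-covered at $t$, and $\Theta_I$ is $1/(14\Lambda)$-flat on $J'$. Then $\dist(\nabla\phi(t),\mathcal M)\le(K+1)/h$.
\end{lemma}
\begin{proof}
Let $\theta$ be the covering phase. By Fact~\ref{fac:markov}, $\nabla(\phi-\theta)$ varies over $J'$ by at most $4dD^2\Lambda/H\le\kappa/h$. So some candidate $\psi^*$ has $|\nabla(\phi-\psi^*)|\le2\kappa/h$ on $J'$. Then $\ee(\phi-\psi^*)$ is within $2\pi d\kappa\le\tau_1/4$ of a unimodular constant on $J'$.

Hence the estimate for $\psi^*$ exceeds $\tau_1\|f\|_{J'}/2$ in modulus. Every candidate scanned before $\psi^*$ therefore has $|\langle f,\ee(\psi)\rangle_{J'}|>\tau_1\|f\|_{J'}/4$.

Take two selected candidates, and let $\Omega=h|\nabla(\psi-\psi')(t)|\ge K$. By flatness, $h\nabla(\psi-\psi')$ stays on $J'^*$ within $(\Omega+6\Lambda)/(14\Lambda)\le\Omega/2$ of its value at $t$. Lemma~\ref{lem:nsp} gives $|\langle\ee(\psi),\ee(\psi')\rangle_{J'}|\le1/K$. So the Gram matrix of the selected candidates has norm at most $2$, and
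\[
\sum_{\psi\text{ selected}}|\langle f,\ee(\psi)\rangle_{J'}|^2\le2\|f\|_{J'}^2 .
\]
Since $K\tau_1^2/16\ge2$, fewer than $K$ candidates are selected before $\psi^*$. Thus $\nabla\psi^*(t)$ is within $K/h$ of $\mathcal M$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
Choose $\sigma_0$ so small that two conditions hold for every $h\le\sigma_0$. First, $h$ satisfies the bound in Lemma~\ref{lem:refine}. Second, any list of $L$ phases is $1/(14\Lambda)$-flat on all but a $\gamma_1$ fraction of the $h$-cells in an $H$-cell (Corollary~\ref{cor:flat}).

At the first scale, the list $\{0\}$ makes $\phi$ $(2\Lambda/h)$-covered everywhere. At scale $h$, let $G$ be the set of points that satisfy the three conditions on $t$ in Lemma~\ref{lem:refine}. This set is determined before the new points are drawn.

By Lemmas~\ref{lem:refine} and~\ref{lem:list}, with probability $1-2\gamma_1$ the new lists make $\phi$ $(\Lambda/h)$-covered on $G$ outside measure $\gamma_1$. This is the accuracy required at scale $2h$. So each scale loses visible points of expected measure at most $4\gamma_1$.

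At the end, the visible points that are not $(\Lambda/\sigma)$-covered have expected measure at most $4(S+1)\gamma_1=\gamma\tau^2/8$. Lemma~\ref{lem:visible} completes the proof.
\end{proof}

\section{Signal Estimation for Modulated Signals}\label{sec:signal}

\begin{theorem}[Interpolation of modulated signals]\label{thm:mod}
Let $x^*$ be a $(k,D,F)$-modulated signal of weight $\mathcal A$. Procedure \textsc{Interpolate} is given $k,D,F,\epsilon,\delta$ and sample access to $x=x^*+g$. It runs in time $\poly(k,D,1/\epsilon,\log(F/\delta))$, and with probability $1-\epsilon$ it outputs an $(\epsilon,\delta\mathcal A)$-interpolant.
\end{theorem}

Throughout this section, $\gamma=c\epsilon^2$, $B=\lceil C\log(1/(\gamma\delta))\rceil$, $w$ is the window for $(B,\gamma)$, and $\Delta=4(M_w+B)$.

\subsection{Frequency bands}

We work on one cell, rescaled to $U$. The \emph{frequency} of a phase $\psi$ is $\omega(\psi)=\nabla\psi(c_U)$, in the rescaled coordinates.

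\begin{definition}[Band]\label{def:band}
Let $\Psi$ be a family of at most $n$ phases, and let $\rho\ge\Delta$. Put
\[
N(n,\rho)=n(2\rho+1)^d,\qquad Z(n,\rho)=n\,(2\rho+2N(n,\rho)) .
\]
Join two phases of $\Psi$ if their frequencies are within $2\rho+2N$. In each connected component, choose a representative $\psi$. Take all phases $\psi+\langle\xi,\cdot\rangle$, $\xi\in\Z^d$, whose frequency is within $\rho$ of the frequency of some member of the component. Together these phases form $\Band(\Psi,\rho)$.
\end{definition}

The band has at most $N$ members, and each has $|\xi|\le Z$.

\begin{lemma}[Inside or orthogonal]\label{lem:band}
Suppose $\Psi\cup\{\phi\}$ is $1/(4Z)$-flat on $U$. Let $a$ be holomorphic with $|a|\le1$ on $U^*$, and let $f=w\,a\,\ee(\phi)$. Let $V$ be the span of the functions $\ee(\chi)$, $\chi\in\Band(\Psi,\rho)$.
\begin{enumerate}
\item The Gram matrix of these functions has eigenvalues in $[1/2,3/2]$.
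\item If $\dist(\omega(\phi),\omega(\Psi))\le\rho-\Delta$, then $\|f-\Pi_Vf\|\le2^{-B}$.
\item If $\dist(\omega(\phi),\omega(\Psi))\ge\rho+\Delta$, then $\|\Pi_Vf\|\le2^{-B}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\chi,\chi'\in\Band(\Psi,\rho)\cup\{\phi\}$ with $\Omega=|\omega(\chi)-\omega(\chi')|\ge2$. By flatness, $\nabla(\chi-\chi')$ stays on $U^*$ within $(\Omega+2Z)/(4Z)\le\Omega/2$ of its central value. So Lemma~\ref{lem:nsp} applies to $\chi-\chi'$.

Functions from one component are orthonormal. For different components $\Omega>2N$, so the inner product is at most $1/(2N)$ in modulus. This proves Part 1.

Next consider any frequencies that are pairwise at distance at least $1$, and whose distances $\Omega$ from $\omega(\phi)$ are at least $\Delta$. Summing over dyadic shells and using the choice of $B$,
\begin{equation}\label{eq:tail}
\sum\Big(\frac{M_w+B}{\Omega}\Big)^{2B}\le\sum_{j\ge0}(5\cdot2^j\Delta)^d(4\cdot2^j)^{-2B}\le\frac{4^{-B}}2 .
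\end{equation}
In Part 3 the frequencies of the band form such a set. By Part 1, $\|\Pi_Vf\|^2\le2\sum_\chi|\langle f,\ee(\chi)\rangle|^2\le4^{-B}$.

For Part 2, let $\psi$ represent the component of the phase nearest to $\phi$. Then $|\omega(\phi)-\omega(\psi)|\le Z$, so $\nabla(\phi-\psi)$ stays within $1/4$ of its central value on $U^*$. Expand $f$ in the orthonormal basis $\ee(\psi+\langle\xi,\cdot\rangle)$, $\xi\in\Z^d$. The basis functions outside the band have $\Omega>\Delta$. Now apply Lemma~\ref{lem:nsp} and \eqref{eq:tail}.
\end{proof}

\subsection{The algorithm}

We choose the parameters in the following order. Each is polynomially bounded, or has polynomially bounded inverse.
\begin{enumerate}
\item Let $R=\lceil k/\gamma\rceil$, $N_0=N(k,\Delta)$, $Z_0=Z(k,\Delta)$ and $\tau=\epsilon/\sqrt{2N_0}$.
\item Take $L,\Lambda,H,\sigma_0$ from Theorem~\ref{thm:phase}, with $F_0=F+Z_0$ and with $\gamma/(k(2Z_0+1)^d)$ in place of $\gamma$.
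\item Let $n=RL+1$ and $\eta=1/(4Z(n,\Lambda+2R\Delta))$.
\item Take $\sigma\le\sigma_0$ small enough for Corollary~\ref{cor:flat} to apply to $2k+d(n+k)^2$ polynomials of degree $D$, with parameters $\eta$ and $\gamma$.
\end{enumerate}

\paragraph{Procedure \textsc{Interpolate}.}
Set $\Psi_I=\{0\}$ for every $H$-cell $I$. Repeat the following for $R$ rounds.
\begin{enumerate}
\item For each $\sigma$-cell $J\subset I$, draw $\rho$ uniformly from $\{\Lambda+2j\Delta:1\le j\le R\}$. Let $v_J$ be the least-squares fit (Lemma~\ref{lem:ls}) to $wx$ from the span of $\Band(\Psi_I,\rho)$. Here $w$ and the band are rescaled to $J$.
\item Let $f=wx-v_J$ on each $J$. Run \textsc{PhaseEst} on $f$, and add its lists to the sets $\Psi_I$.
\end{enumerate}
Finally choose one round uniformly at random. Output $y=v_J$ on each $J$, taken from that round.

\subsection{Estimation error}

Move constants from $\theta_j$ into $a_j$ so that $\max_U\Re\theta_j=0$. Write $\theta_j=u_j+2\pi\ii\phi_j$, where $u_j,\phi_j$ are real polynomials. We call a $\sigma$-cell $J\subset I$ \emph{good} in a round if:
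\begin{enumerate}
\item[(G1)] all $a_j$, all $u_j$, and the family $\Psi_I\cup\{\phi_1,\dots,\phi_k\}$ are $\eta$-flat on $J$;
\item[(G2)] no distance $\dist(\omega(\phi_j),\omega(\Psi_I))$ lies in $(\rho-\Delta,\rho+\Delta)$;
\item[(G3)] the conclusion of Lemma~\ref{lem:ls} holds for $v_J$;
\item[(G4)] $J$ is not missed for any phase $\phi_j+\langle\xi,\cdot\rangle/\sigma$ with $\xi\in\Z^d$, $|\xi|\le Z_0$.
\end{enumerate}
Here $\Psi_I$ is the set at the start of the round. In each round, a uniformly random cell fails to be good with probability at most $4\gamma$. For (G2), this is because each $j$ rules out at most one of the $R$ radii.

We call $j$ \emph{captured} on $J$ if $\dist(\omega(\phi_j),\omega(\Psi_I))\le\Lambda+\Delta$.

\begin{lemma}[Progress or accuracy]\label{lem:progress}
Suppose $J$ is good in a round. Then either the round captures a new index on $J$, or
\[
\|v_J-wx^*\|_J\le(1+O(\epsilon))\|g\|_J+O(2^{-B}\mathcal A).
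\]
\end{lemma}
\begin{proof}
All norms are on $J$. By (G1), for $z\in J^*$ we have $\Re u_j(z)\le u_j(c_J)+\eta|u_j(c_J)|\le0$. Hence $|a_je^{u_j}|\le2\sup_U|a_j|$ on $J^*$.

Call $j$ \emph{far} if its distance in (G2) is at least $\rho+\Delta$. A far index is not yet captured. Let $\Pi$ be the projection onto the span used for $v_J$, and put
\[
s=\sum_{j\text{ far}}w\,a_je^{\theta_j},\qquad g_1=(I-\Pi)(wg),\qquad r=(I-\Pi)(wx),\qquad\zeta=2^{1-B}\mathcal A .
\]
By (G2) and Lemma~\ref{lem:band}, $\|(I-\Pi)(wx^*)-s\|\le\zeta$. So $\|r-s-g_1\|\le\zeta$. By (G3), $\|f-r\|\le\epsilon\|r\|$.

Now consider $\mathcal B=\Band(\{\phi_j:j\text{ far}\},\Delta)$, formed with $n=k$. Let $\Pi'$ be the projection onto its span. By Lemma~\ref{lem:band}, $\|s-\Pi's\|\le\zeta$.

\paragraph{Case 1: $|\langle f,\ee(\chi)\rangle|>\tau\|f\|$ for some $\chi\in\mathcal B$.}
By (G4), the round adds a phase whose frequency is within $\Lambda$ of $\omega(\chi)$. Also $\omega(\chi)$ is within $\Delta$ of $\omega(\phi_j)$ for some far $j$. This index becomes captured.

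\paragraph{Case 2: there is no such $\chi$.}
Then $\|\Pi'f\|^2\le2N_0\tau^2\|f\|^2=\epsilon^2\|f\|^2$. Therefore
\[
\|s\|\le\|\Pi'f\|+\|f-s\|+\zeta\le\|g_1\|+3\epsilon\|r\|+2\zeta,
\]
where the second step uses $\|f\|\le2\|r\|$ and $\|f-s\|\le\|g_1\|+\epsilon\|r\|+\zeta$. Since $\|r\|\le\|s\|+\|g_1\|+\zeta$, we get
\[
\|s\|\le(1+O(\epsilon))\|g_1\|+O(\zeta),\qquad\|r\|=O(\|g_1\|+\zeta).
\]
Finally,
\[
wx^*-v_J=(I-\Pi)(wx^*)-\Pi(wg)+(f-r).
\]
The first two terms are orthogonal, and $\|g_1\|^2+\|\Pi(wg)\|^2\le\|g\|^2$. The claimed bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mod}]
The sets $\Psi_I$ only grow. So on each cell, at most $k$ rounds capture a new index. Let $\mathcal E$ consist of the points where $w\ne1$, together with the cells that are not good or capture a new index in the output round. Then
\[
\mathbb E[\vol\,\mathcal E]\le2d\gamma+4\gamma+k/R\le\epsilon^2 ,
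\]
so $\vol\,\mathcal E\le\epsilon$ with probability $1-\epsilon$. Lemma~\ref{lem:progress} and Minkowski's inequality give
\[
\|y-x^*\|_{L^2(U\setminus\mathcal E)}\le(1+O(\epsilon))\|g\|_U+\delta\mathcal A .
\]
There are $R$ rounds and $\sigma^{-d}$ cells, and one sample of $f$ costs one sample of $x$. So the running time is polynomial. Rescaling $\epsilon$ completes the proof.
\end{proof}

\section{Holonomic Interpolation}\label{sec:holo}

\begin{theorem}[Holonomic interpolation]\label{thm:holo}
There is an algorithm that is given $k,D,F,\epsilon,\delta$ and sample access to $x=x^*+g$, and runs in time $\poly(k,D,1/\epsilon,\log(F/\delta))$. With probability $1-\epsilon$ its output is:
\begin{enumerate}
\item[(a)] an $(\epsilon,\delta\|Y\|_U)$-interpolant, if $x^*$ is the first coordinate of a square-integrable solution $Y$ of a $(k,D,F)$-system;
\item[(b)] an $(\epsilon,\delta\|x^*\|_U)$-interpolant, if $d=1$ and $x^*\in L^2$ solves \eqref{eq:ode} away from the zeros of $p_k$, where $p_k\ne0$, $\deg p_j\le D$ and $\sup_U|p_j|\le F\sup_U|p_k|$.
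\end{enumerate}
\end{theorem}

We reduce to Theorem~\ref{thm:mod}. The constructions below are used only in the analysis. The letter $P$ denotes a quantity $\poly(k,D,1/\gamma,\log F)$ that may grow from line to line.

\subsection{A two-point bound}

The next lemma needs no upper bound on the characteristic roots and no gap between them.

\begin{lemma}[Two-point bound]\label{lem:two}
Let $\chi(s,\lambda)=\sum_{j=0}^nb_j(s)\lambda^j=\prod_{i=1}^n(\lambda-\lambda_i(s))$, where the $\lambda_i(s)$ are holomorphic on $|s|\le2$. Write $\lambda_i=\lambda_i(0)$. Suppose that for some $\kappa\in(0,1)$, all $i$ and all $|s|\le2$,
\[
|\lambda_i|\ge1,\qquad|\Re\lambda_i|\ge\kappa|\lambda_i|,\qquad|\lambda_i(s)-\lambda_i|\le\frac{\kappa}{16n^2}|\lambda_i| .
\]
If $\sum_j(b_jf)^{(j)}=0$ on $[-1,1]$, then
\[
\max_{[-1,1]}|f|\le(Cn/\kappa)^{n+2}\mathcal J,\qquad\text{where }\mathcal J=\max_{j<n,\,\pm}|f^{(j)}(\pm1)| .
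\]
\end{lemma}
\begin{proof}
Consider the open discs with center $\lambda_i$ and radius $|\Re\lambda_i|/2$. Let $\Gamma_-$ and $\Gamma_+$ be the boundaries of the unions of these discs in the left and right half-planes, and let $\Gamma=\Gamma_-\cup\Gamma_+$. Each circle contributes at most $2\pi$ to the following integral, so
\begin{equation}\label{eq:length}
\int_\Gamma\frac{|d\lambda|}{|\Re\lambda|}\le2\pi n .
\end{equation}
On $\Gamma$ we have $|\lambda|\ge1/2$, and $|\lambda-\lambda_i|\ge\kappa|\lambda_i|/2$ for all $i$. Consequently,
\begin{equation}\label{eq:contour}
\Big|\frac{\chi(s,\lambda)}{\chi(0,\lambda)}-1\Big|\le\frac1{4n},\qquad\prod_i(|\lambda|+|\lambda_i|)\le(5/\kappa)^n|\chi(0,\lambda)| .
\end{equation}

Define $T(s,\lambda)=\sum_j\sum_{m<j}\lambda^{j-1-m}(b_jf)^{(m)}(s)$. This is a polynomial in $\lambda$ of degree at most $n-1$, and its coefficient of $\lambda^{n-1}$ is $f(s)$. Hence
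\[
f(s)=\frac1{2\pi\ii}\oint_\Gamma\frac{T(s,\lambda)}{\chi(0,\lambda)}\,d\lambda .
\]
The equation for $f$ gives $\partial_sT=\lambda T-\chi(s,\lambda)f$. On $\Gamma_\pm$ we solve this from the endpoint $\pm1$:
\[
T(s,\lambda)=e^{\lambda(s\mp1)}T(\pm1,\lambda)-\int_{\pm1}^se^{\lambda(s-s')}\chi(s',\lambda)f(s')\,ds' .
\]
All the exponentials here have modulus at most $1$. We substitute this into the formula for $f(s)$ and bound the two terms.

In the integral term we may replace $\chi(s',\lambda)/\chi(0,\lambda)$ by this ratio minus $1$, because $\oint_{\Gamma_\pm}e^{\lambda(s-s')}d\lambda=0$. The modulus of the exponential has integral at most $1/|\Re\lambda|$ in $s'$. By \eqref{eq:length} and \eqref{eq:contour}, this term is at most $\frac14\max|f|$.

For the boundary term, let $e_j$ be the $j$-th elementary symmetric function of $|\lambda_1|,\dots,|\lambda_n|$. Then $|b_j|\le2^ne_{n-j}$ on $|s|\le2$. Cauchy's estimate, Leibniz's rule and $|\lambda|\ge1/2$ give
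\[
|T(\pm1,\lambda)|\le(Cn)^{n+1}\mathcal J\,|\lambda|^{-1}\prod_i(|\lambda|+|\lambda_i|) .
\]
By \eqref{eq:length} and \eqref{eq:contour}, this term is at most $(Cn/\kappa)^{n+2}\mathcal J$. Taking the maximum over $s$ proves the lemma.
\end{proof}

\subsection{Bounded projections}

\begin{lemma}[Bounded projections]\label{lem:proj}
Fix a $(k,D,F)$-system. Every $t\in U$ outside a set of measure $\gamma$ is the center of a polydisc of radius $1/P$ with the following properties. On the polydisc, $q\neq0$ and $\|A_i/q\|\le2^P$. Moreover, there is an invertible matrix solution $\Phi$ such that the rank-one projections
\[
X_j=\Phi\,e_je_j^\top\,\Phi^{-1}\qquad(j=1,\dots,k)
\]
have norm at most $2^P$ on the polydisc. Here $e_j$ is the $j$-th standard basis vector.
\end{lemma}
\begin{proof}
For a constant matrix $M$, the function $X=\Phi M\Phi^{-1}$ satisfies $q\,\partial_iX=A_iX-XA_i$. We will find two points $z_\pm$, independent of $M$, such that
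\begin{equation}\label{eq:twopoint}
\|X(z)\|\le2^P\max_\pm\|X(z_\pm)\|\qquad\text{for all }|z-t|\le1/P .
\end{equation}
This suffices. Take a singular value decomposition $\Phi(z_+)\Phi(z_-)^{-1}=W_+\Sigma W_-^*$, and normalize $\Phi$ so that $\Phi(z_-)=W_-$. Then $\Phi(z_+)=W_+\Sigma$. So $X_j(z_\pm)=W_\pm e_je_j^\top W_\pm^*$, which has norm $1$.

\paragraph{Scalar equations along parabolas.}
For $\pi=(u_0,u_1,u_2)\in\CC^{3d}$, let
\[
\pi(s)=(u_0+u_1s+u_2s^2,\ u_1+2u_2s,\ u_2).
\]
This is the flow of the vector field $\mathcal D=u_1\cdot\nabla_{u_0}+2u_2\cdot\nabla_{u_1}$.

Let $f(\pi)$ be one entry of $X(u_0)$. By induction, $q^j\mathcal D^jf$ is a linear form in the $k^2$ entries of $X$. Its coefficients are polynomials in $\pi$ of degree at most $j(D+1)$, and they do not depend on $M$. The forms for $j=0,\dots,k^2$ are linearly dependent over $\CC(\pi)$. Cramer's rule and Leibniz's rule therefore give
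\begin{equation}\label{eq:scalar}
\sum_{j=0}^n\mathcal D^j(g_jf)=0,\qquad n\le k^2,\quad g_n\ne0,
\end{equation}
with polynomials $g_j(\pi)$ of degree $\poly(k,D)$. If $n=0$, then $f=0$ and there is nothing to prove for this entry.

\paragraph{The roots are flat.}
Let $\widehat\chi$ be the product of the distinct irreducible factors of $\sum_jg_j(\pi)\lambda^j$ that involve $\lambda$, omitting the factor $\lambda$ itself. We apply Lemma~\ref{lem:flat} with $\eta=1/2$ to $q(u_0)$ and, for all $k^2$ entries, to $g_n$, to $\widehat\chi(\pi,0)$, and to the discriminant of $\widehat\chi$ in $\lambda$.

For all $t$ outside measure $\gamma$, we obtain a point $\pi_0=(t,v_1,v_2)\in[0,1]^{3d}$ and a radius $r=1/P$. On the polydisc $|\pi-\pi_0|\le r$, each of these polynomials is nonzero and within a factor $2$ of its central modulus. We scale so that $g_n(\pi_0)=1$.

Cauchy's estimate gives $1=\sup_U|q|\le(C/r)^D|q(t)|$. Hence $\|A_i/q\|\le2^P$ on the polydisc. The roots of $\widehat\chi$ are holomorphic there, nonzero and pairwise distinct.

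Restrict one root $\lambda$ to a disc in a complex line, and let $m=\deg\widehat\chi$. Suppose $\lambda$ takes a value $\lambda^0$ more than $m$ times. Then $\widehat\chi(\cdot,\lambda^0)$ vanishes on the line. Since the roots never meet, $\lambda$ is then constant. It follows that the image of $\log\lambda$ contains no disc of radius $4(m+1)$, since such a disc has $m+1$ points with the same exponential.

By Fact~\ref{fac:bloch}, $|\nabla\log\lambda|\le Cm/r$ on the polydisc of radius $r/2$. Put $\kappa=1/(2k^4)$. For some $\ell=1/P$ with $20\ell\le r/2$, every root of every polynomial $\sum_jg_j\lambda^j$ therefore satisfies
\begin{equation}\label{eq:rootflat}
|\lambda(\pi)-\lambda(\pi_0)|\le\frac{\kappa\,|\lambda(\pi_0)|}{16k^4(1+3k^4)}\qquad\text{for }|\pi-\pi_0|\le20\ell .
\end{equation}

\paragraph{Choosing the endpoints.}
There are at most $k^4$ roots in all. So some $\mu\in\{3j/\ell:0\le j\le k^4\}$ has $|\lambda(\pi_0)+\mu|\ge1/\ell$ for all of them. This implies $|\lambda(\pi_0)|\le(1+3k^4)|\lambda(\pi_0)+\mu|$.

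Next choose $\nu\in\CC$ with $|\nu|=\ell$ such that every number $\lambda'=\nu(\lambda(\pi_0)+\mu)$ has $|\Re\lambda'|\ge\kappa|\lambda'|$. Such a $\nu$ exists, because a random argument fails for each root with probability at most $\kappa$. Set
\[
z_\pm=t\pm v_1\nu+v_2\nu^2 .
\]

Given $z$ with $|z-t|\le\ell^3$, let $\pi=(z,\ v_1,\ v_2-(z-t)/\nu^2)$. The first component of $\pi(\nu s)$ equals $z$ at $s=0$ and $z_\pm$ at $s=\pm1$. Also $|\pi(\nu s)-\pi_0|\le20\ell$ for $|s|\le2$.

By \eqref{eq:scalar} and \eqref{eq:rootflat}, the function $s\mapsto e^{\mu\nu s}(g_nf)(\pi(\nu s))$ satisfies the hypotheses of Lemma~\ref{lem:two}, with roots $\nu(\lambda(\pi(\nu s))+\mu)$. Its derivatives of order less than $n$ at $\pm1$ are at most $2^P\|X(z_\pm)\|$. This follows from the equation for $X$, Cauchy's estimates for $A_i/q$ and $g_n$, and $|\mu\nu|\le3k^4$. Lemma~\ref{lem:two} at $s=0$ now gives \eqref{eq:twopoint}.
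\end{proof}

\subsection{Reduction to modulated signals}

\begin{lemma}[Local normal form]\label{lem:normal}
There is a side length $H_0=1/P$, depending only on $k,D,F,\gamma$, with the following property. Let $Y$ solve a $(k,D,F)$-system, and let $x^*$ be its first coordinate. On all but a $2\gamma$ fraction of the $H_0$-cells $I$, we have $\|A_i/q\|\le2^P$ and
\[
x^*=\sum_{j=1}^ka_je^{\theta_j},\qquad\Re\theta_j\le0 .
\]
Here $a_j,\theta_j$ are holomorphic on $I^*$, with $|\nabla\theta_j|\le2^P$ and $|a_j|\le2^P\sup_I|Y|$ on $I^*$.
\end{lemma}
\begin{proof}
Take a coarse grid whose side is at most $1/100$ of the radius in Lemma~\ref{lem:proj}. All but a $\gamma$ fraction of its cells contain a non-exceptional point.

For such a cell, approximate the diagonal entries of the $X_j$ to within $1/(10k)$ on half of the polydisc. Taylor polynomials of degree $O(P)$ suffice. By Corollary~\ref{cor:flat}, we can choose $H_0$ so that these polynomials are $0.1$-flat on all but a $\gamma$ fraction of the $H_0$-cells $I$ in the coarse cell. Fix such an $I$.

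Since $\operatorname{tr}X_j=1$, some diagonal entry $(X_j)_{mm}$ has modulus at least $1/k$ at $c_I$. By flatness, its modulus is at least $1/(2k)$ on all of $I^*$. So $b=X_je_m/(X_j)_{mm}$ is holomorphic on $I^*$, with $|b|\le2^P$ and $b_m=1$.

On $I$ the solution $Y$ is $\Phi$ times a constant vector, so it extends to $I^*$. We have $Y=\sum_jX_jY$, and each $X_jY$ is a solution. Since $X_j$ has rank one, $X_jY=fb$ for a scalar function $f$. The $m$-th coordinate of \eqref{eq:sys} reads
\[
\partial_if=f\cdot(A_ib)_m/q .
\]
Hence $f=0$, or $f=\alpha e^{\theta_j}$ with $|\nabla\theta_j|\le2^P$ on $I^*$. Normalize so that $\max_I\Re\theta_j=0$. Then $|\alpha|\le2^P\sup_I|Y|$, and we take $a_j=\alpha b_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holo}]
In case (b), use the companion system for $Y=(x^*,\dots,(x^*)^{(k-1)})$, with $q=p_k/\sup_U|p_k|$. Let $\mathcal N=\|Y\|_U$ in case (a), and $\mathcal N=\|x^*\|_U$ in case (b). Put $\gamma=\epsilon^2/4$, and let $I$ be a non-exceptional cell of Lemma~\ref{lem:normal}.

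We first show that $Y_{\max}=\sup_I|Y|$ is at most $2^P\mathcal N$. On $I$ we have $|\partial_iY|\le2^PY_{\max}$. So $|Y|\ge Y_{\max}/2$ on a subcube of side $2^{-O(P)}$, which settles case (a).

In case (b), take a subinterval of length $h$ with an endpoint at a maximum of $|Y|$. Consider the Taylor polynomial of $x^*$ of degree $k-1$ at that point. Its root mean square on the subinterval is at least $(Ck)^{-Ck}h^{k-1}Y_{\max}$, while the remainder is at most $2^Ph^kY_{\max}$. Taking $h=2^{-P'}$ for a larger polynomial $P'$ proves the claim.

Now truncate the Taylor series of $a_j$ and $\theta_j$ at $c_I$, at degree $D'=O(P+\log(1/\delta))$. The series converge geometrically on $I$. So, after rescaling $I$ to $U$, the signal $x^*$ is uniformly within $\delta\mathcal N/4$ of a $(k,D',2^P)$-modulated signal of weight at most $2^P\mathcal N$. We treat the difference as noise.

The algorithm runs \textsc{Interpolate} on every $H_0$-cell, with parameters $(k,D',2^P,\gamma,2^{-P-1}\delta)$. Consider a non-exceptional cell on which the run succeeds. Outside a $\gamma$ fraction of that cell, the normalized error is at most $(1+\gamma)\|g\|_I+\delta\mathcal N$.

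Let $\mathcal E$ consist of the exceptional cells, the cells with failed runs, and these $\gamma$ fractions. Its expected measure is at most $4\gamma=\epsilon^2$. Markov's and Minkowski's inequalities complete the proof.
\end{proof}

\begin{remark}[Sums of special functions]\label{rem:sums}
Suppose $x^*=x_1+\dots+x_k$, where each $x_j$ solves its own equation as in case (b). Take the direct sum of the companion systems, and change basis so that $x^*$ is the first coordinate. Let $q$ be the normalized product of the leading coefficients. The rank, the degree and $\log F$ all stay polynomial. Bounding $Y_{\max}$ block by block gives an $(\epsilon,\delta\sum_j\|x_j\|_U)$-interpolant.
\end{remark}

\appendix
\section{The Exceptional Set Is Necessary}\label{sec:lower}

\begin{theorem}[Whole-window lower bound]\label{thm:lower}
Let $d=1$, and let $k=2^m$ be large. Put $D=2k$, $F=2^{Ck\log^2k}$ and $\delta=e^{-\sqrt k}$. Suppose an algorithm achieves $\|y-x^*\|_U\le2\|g\|_U+\delta$ with probability $1/2$, for every noise $g$ and every $(k,D,F)$-modulated signal $x^*=\frac1k\sum_{j=1}^k\pm\ee(\phi_j)$. Then it takes $\Omega(k^{m/4})$ samples.
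\end{theorem}
\begin{proof}
Let $r=k^{-1/4}$ and $W=r^m$. For $|t|\le1$ define
\[
\alpha_l(t)=\tfrac12\big(1-(t/r^{l-1})^2\big)^k,\qquad u(t)=\prod_{l=1}^m\frac{1-\ee(\alpha_l(t))}2 .
\]
Expanding the product shows that every translate $u(t-t_0)$, $t_0\in U$, has the stated form.

Every factor has modulus at most $1$. If $r^l\le|t|\le r^{l-1}$, then $0\le\alpha_l(t)\le e^{-\sqrt k}/2$. Hence $|u|\le2\delta$ for $W\le|t|\le1$. If $|t|\le W/k$, then every $\alpha_l(t)$ is within $1/(2k)$ of $1/2$, so $|u(t)|\ge1/2$.

Choose $t_0$ uniformly from $\Omega(1/W)$ points of $[1/4,3/4]$ that are $4W$ apart. Let $x^*=u(\cdot-t_0)$ and $x=x^*\cdot\mathbf 1_{|t-t_0|\le W}$, so that $\|g\|_U\le2\delta$. Signals with different centers are at distance $\Omega(\sqrt{W/k})$, which exceeds $10\delta$. So any one output is correct for at most one center.

Fix the coins, and run the algorithm on the zero function. If it takes $n$ samples, then all but $n$ centers produce this same run. The success probability is therefore $O((n+1)W)$, and $n=\Omega(1/W)$.
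\end{proof}

\end{document}
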